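# Prime divisors of orbits and the dimension of arboreal Galois groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Jones's conjecture that the primes dividing an orbit of a stable, postcritically infinite quadratic polynomial have density zero. We extend it to a large class of rational maps of any degree over number fields. We also show that the arboreal Galois group of such a quadratic polynomial has Hausdorff dimension one. Finally, in every degree, 100% of monic integer polynomials are stable and have both properties. All results are unconditional.

## 1. Introduction

Let $K$ be a number field, let $f\in K(x)$ have degree $d\ge2$, and write $f^n$ for its $n$-th iterate. For $a,b\in\mathbb P^1(K)$ put
$$\mathcal P(f,a,b)=\{\mathfrak p:\ f^n(b)\equiv a \bmod \mathfrak p\text{ for some }n\ge0\text{ with }f^n(b)\ne a\}.$$
For $a=0$ this is the set of primes dividing the orbit of $b$.

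Let $T$ be the rooted tree whose $n$-th level is $f^{-n}(a)$. For $\alpha\in\mathbb P^1(\bar K)$ put
$$G_n(\alpha)=\operatorname{Gal}\big(K(f^{-n}(\alpha))/K(\alpha)\big),\qquad G_n=G_n(a).$$
A point is *postcritical* if it equals $f^n(\gamma)$ with $\gamma$ critical and $n\ge1$. If $\alpha$ is not postcritical, then $G_n(\alpha)$ is a subgroup of the automorphism group $W_n$ of the $d$-ary tree of height $n$. For $a$ not postcritical, the Hausdorff dimension of the arboreal Galois group $\varprojlim G_n$ (see [BJ], [LP]) is
$$\dim(f,a)=\liminf_{n\to\infty}\frac{\log|G_n|}{\log|W_n|}.$$

A polynomial is *stable* if all its iterates are irreducible. The pair $(f,a)$ is *eventually stable* if $a$ is not periodic and the number of Galois orbits on $f^{-n}(a)$ is bounded. If $f$ is stable, then $(f,0)$ is eventually stable. For a finite permutation group $H$, let $\operatorname{FPP}(H)$ be the proportion of elements having a fixed point.

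### Previous results

Odoni proved that $\mathcal P(x^2-x+1,0,b)$ has density zero [O2]. He also proved that, for each $\varepsilon>0$, almost all monic $f\in\mathbb Z[x]$ of degree $d$ give upper density below $\varepsilon$ [O1]. Jones [J] obtained density zero for four one-parameter families of quadratics and made the following conjecture, recorded as Conjecture 20.10 in [Be].

> **Conjecture (Jones, 2008).** Let $f\in\mathbb Z[x]$ be monic, quadratic and stable, with infinite critical orbit. Then $\mathcal P(f,0,b)$ has density zero for all $b\in\mathbb Z$.

Hamblen, Jones and Madhu [HJM] treated $x^d+c$ with $a=0$ and $\mu_d\subset K$, under further conditions on $c$. Surjectivity or finite index of the arboreal representation implies both density zero and dimension one. These properties are known for special families; see [J], [Ka] and, most recently, Stoll [S]. For general $f$ as in the conjecture, finite index is known under the $abc$ conjecture, by Gratton, Nguyen and Tucker [GNT].

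Fixed-point proportions are well understood when $a$ is transcendental [JKMT], [FR], [R], but those results do not pass to a given $a\in K$. Ahmadi, Luca, Ostafe and Shparlinski [ALOS] showed that almost all monic quadratics are stable.

### New results

Call a critical point $\gamma$ *free* if the equation $f^i(\gamma')=f^j(\gamma)$, with $\gamma'$ critical and $1\le i\le j$, forces $\gamma'=\gamma$ and $i=j$. A condition of this kind appears in [JKMT]. The finite critical point of a quadratic polynomial, or of $x^d+c$, is free exactly when its orbit is infinite. The *multiplicity* of $\gamma$ is the local degree of $f$ at $\gamma$.

**Theorem A.** *Let $(f,a)$ be eventually stable, and let $f$ have a free critical point of multiplicity $e$. Assume one of the following:*

*(i) $e$ is a prime power, and either $e$ is even or $e\nmid d$;*

*(ii) $f=x^d+c$, and $K$ contains a primitive $q$-th root of unity for some prime $q\mid d$.*

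*Then $\operatorname{FPP}(G_n)\to0$, and $\mathcal P(f,a,b)$ has natural density zero for every $b\in\mathbb P^1(K)$. In particular, Jones's conjecture is true.*

Taking $b=a$ shows that $a$ is periodic modulo only a density zero set of primes. Some hypothesis like (i) or (ii) is needed, since $x^3+2$ permutes $\mathbb F_p$ whenever $p\equiv2 \bmod 3$.

**Theorem B.** *Let $f\in K[x]$ be quadratic with infinite critical orbit. If $(f,a)$ is eventually stable and $a$ is not postcritical, then $\dim(f,a)=1$.*

**Corollary.** *Let $f=x^2+c$ with $c\in\mathbb Z\setminus\{0,-1,-2\}$. Then $\mathcal P(f,a,b)$ has density zero for all $a,b\in\mathbb Q$. Moreover $\dim(f,a)=1$ whenever $a\in\mathbb Q$ is neither periodic nor postcritical.*

**Theorem C.** *Fix $d\ge2$. Among the monic $f\in\mathbb Z[x]$ of degree $d$ with coefficients in $[-X,X]$, the proportion having all the following properties tends to $1$ as $X\to\infty$:*

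1. *$f$ is stable;*
2. *$\mathcal P(f,0,b)$ has density zero for every $b\in\mathbb Q$;*
3. *$\dim(f,0)=1$.*

Part 1 extends [ALOS] to all degrees, and part 2 replaces Odoni's $\varepsilon$ by $0$.

We do not prove finite index, and we do not prove eventual stability in general. The latter was conjectured for all non-periodic $a$ in [JL]. Tucker's counterexample [T] is a power map, which has no free critical point.

### Method

The arithmetic input is König's idea [K] of producing Galois elements of prescribed cycle type as inertia generators at non-primitive prime divisors of a critical orbit. He uses them to show that full cycles are rare. We use them to control $G_k(\alpha)$, for fixed $k$, at *every* sufficiently deep vertex $\alpha$ (§3). A union bound then gives Theorem A (§4). A local-to-global principle for groups acting on trees (§5) gives Theorem B (§6). Theorem C also uses primes modulo which $0$ is a fixed point (§7).

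## 2. Preliminaries

**Reduction.** Let $\mathfrak p$ be a prime of $K$, and extend its normalized valuation $v$ to $\bar K_{\mathfrak p}$. For $P=[x:y]$ and $Q=[x':y']$ with coprime integral coordinates, put $\iota(P,Q)=v(xy'-x'y)$. This is positive exactly when $P\equiv Q$.

Suppose $\phi=[F:G]$ has good reduction. Gauss's lemma applied to $y'F-x'G$ gives
$$\iota(\phi(P),Q)=\sum_{R\in\phi^{-1}(Q)}\iota(P,R),\tag{1}$$
with preimages counted with multiplicity. It also shows that the multiset $\phi^{-1}(Q)$ reduces to the fibre of the reduced map over the reduction of $Q$.

**Lemma 1.** *Let $(f,a)$ be eventually stable. There is $n_0$ such that each vertex $\alpha$ of level at least $n_0$ is not postcritical and has $G_n(\alpha)$ transitive on $f^{-n}(\alpha)$ for all $n$.*

*Proof.* Since $a$ is not periodic, the sets $f^{-n}(a)$ are disjoint. So only finitely many of them contain a critical point. The number of Galois orbits on $f^{-n}(a)$ is nondecreasing, hence eventually constant. From then on, the preimage of an orbit is a single orbit. ∎

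**Wreath products.** Write $H'$ for the commutator subgroup of $H$. We use the standard facts that $W_k/W_k'\cong(\mathbb Z/2)^k$ and $W_3''\ne1$. A *transposition* in $W_n$ swaps two sibling leaves and fixes all other vertices.

**Lemma 2.** *Let $H\le W_k$. Suppose that the stabilizer of each non-leaf vertex is $2$-transitive on its children, and that for each $1\le n\le k$ the image of $H$ in $W_n$ contains a transposition. Then $H=W_k$.*

*Proof.* The group $H$ is transitive on each level, so its image in $W_n$ contains all transpositions, by conjugation. These generate $\ker(W_n\to W_{n-1})$. Induct on $n$. ∎

Call a vertex *$k$-full* if its stabilizer induces all of $W_k$ on the $k$ levels below it. For a vertex $\alpha$ of $T$, this means $G_k(\alpha)=W_k$.

## 3. Inertia at deep vertices

The next lemma is König's argument [K, §3], applied to $f^j$ and at all large levels. Step 1 is a version of [Br, Lemma 12]. We give a complete proof.

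**Lemma 3.** *Let $\gamma$ be a free critical point of multiplicity $e$. Let $q$ be a prime dividing $e$, and let $e_q$ be the largest power of $q$ dividing $e$. Suppose $a$ is not postcritical. Fix $j\ge1$ and a finite set $S$ of rational primes.*

*For every sufficiently large $m$ there are $\alpha\in f^{-m}(a)$ and $\sigma\in\operatorname{Gal}(\bar K/K(\alpha))$ such that:*

- *$\sigma$ lies in an inertia group at a prime not above $S$;*
- *$\sigma$ fixes $f^{-(j-1)}(\alpha)$ pointwise;*
- *$\sigma$ moves exactly $e$ points of $f^{-j}(\alpha)$; these are siblings, and they lie in cycles of lengths divisible by $e_q$.*

*Proof.* We may enlarge $K$, so assume that $\gamma$ and the points of $f^{-3}(a)$ are $K$-rational. Put $b=f^j(\gamma)$. By freeness:

- $b$ has infinite orbit;
- $b$ is not a critical value of $f^{j-1}$;
- the fibre of $f^j$ over $b$ consists of $\gamma$, with multiplicity $e$, and simple points.

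Choose eight distinct points $\theta_1,\dots,\theta_8\in f^{-3}(a)$ and linear forms $\ell_i$ over $K$ vanishing at them. Put $u=\ell_1\ell_2\ell_3\ell_4/(\ell_5\ell_6\ell_7\ell_8)$.

Enlarge $S$ to contain all primes up to $d$. Enlarge it further so that, outside $S$, the map $f$ has good reduction, each $\ell_i$ has coprime integral coefficients, and reduction is injective on each of the sets $f^{-3}(a)$, $f^{-(j-1)}(b)$ and $f^{-j}(b)$.

*Step 1: for all large $m$, some $\mathfrak p$ outside $S$ has $q\nmid\iota(f^m(b),a)$.*

Note that $f^m(b)\ne a$, because $a$ is not postcritical. Suppose the assertion fails for some $m\ge3$, and put $x=f^{m-3}(b)$. At any $\mathfrak p$ outside $S$, formula (1) gives
$$\iota(f^m(b),a)=\sum_{\theta\in f^{-3}(a)}\iota(x,\theta),$$
and at most one term is nonzero. So every term is divisible by $q$, and hence so is $v(u(x))$.

By finiteness of the class group and the unit theorem, $u(x)=\delta y^q$ with $y\in K$ and $\delta$ in a fixed finite subset of $K^\times$. The curve $\delta y^q=u(x)$ is a degree $q$ cover of $\mathbb P^1$, totally ramified over eight points. Its genus is $3q-3\ge3$. By Faltings's theorem there are finitely many possible $x$. Since $b$ has infinite orbit, there are finitely many such $m$.

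*Step 2: choice of $\alpha$.*

Take $m$ and $\mathfrak p$ as in Step 1. Let $E$ be the maximal unramified extension of $K_{\mathfrak p}$. An extension of $E$ of degree $D$ has value group $\frac1D\mathbb Z$. In the sum
$$\iota(f^m(b),a)=\sum_{\alpha\in f^{-m}(a)}\iota(b,\alpha),$$
the conjugates of $\alpha$ over $E$ together contribute the integer $s=[E(\alpha):E]\,\iota(b,\alpha)$. Choose $\alpha$ with $q\nmid s$. Then $s>0$, so $\alpha\equiv b$.

*Step 3: choice of $\sigma$.*

Since $\alpha\equiv b$, the points of $f^{-(j-1)}(\alpha)$ are pairwise incongruent. Exactly $e$ points $x_1,\dots,x_e$ of $f^{-j}(\alpha)$ are congruent to $\gamma$, and each other point of $f^{-j}(\alpha)$ is alone in its residue class. The points $f(x_i)$ are congruent, hence equal, so the $x_i$ are siblings.

The group $\operatorname{Gal}(\bar E/E(\alpha))$ preserves residue classes. On these two levels it can therefore move only the $x_i$. The extension $E(x_1,\dots,x_e)/E(\alpha)$ has degree dividing $e!$, so it is tame and hence cyclic. Let $\sigma$ lift a generator of its Galois group.

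By (1), $\iota(\alpha,b)=e\,\iota(x_i,\gamma)$. Comparing value groups gives $e\mid s\,[E(x_i):E(\alpha)]$. Thus $e_q$ divides $[E(x_i):E(\alpha)]$, which is the length of the cycle of $\sigma$ through $x_i$. ∎

If $G_m$ is transitive on $f^{-m}(a)$, conjugation gives such a $\sigma$ for *every* $\alpha\in f^{-m}(a)$. Taking $j=1,\dots,k$ and applying Lemma 2, we obtain the following.

**Lemma 4.** *Suppose that $f$ has a free critical point of multiplicity $2$, that $a$ is not postcritical, and that every vertex of $T$ is $1$-full. Then for each $k$, all vertices of sufficiently large level are $k$-full.*

## 4. Proof of Theorem A

Let $H\le W_k$ be transitive on the leaves, and let $H_n$ be its image in $W_n$. For a vertex $v$ of level $n-1$, let $Q_v$ be the group of elements of $H_n$ that move only children of $v$. Consider the following condition.

**(D)** For all $1\le n\le k$, all $v$ of level $n-1$, and all $h\in H_n$ fixing $v$, some element of $hQ_v$ fixes no child of $v$.

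The next lemma is a finite version of the martingale argument in [J].

**Lemma 5.** *There are numbers $\varepsilon_k\to0$, depending only on $d$, such that (D) implies $\operatorname{FPP}(H)\le\varepsilon_k$.*

*Proof.* Put $p_n=\operatorname{FPP}(H_n)$, for the action on level $n$. For uniformly random $h\in H_n$, let $Y$ be the number of fixed vertices of level $n-1$. Transitivity gives $\mathbb E[Y]=1$, so $\mathbb E[Y\mid Y\ge1]=1/p_{n-1}$.

By (D), a proportion at least $(d!)^{-Y}$ of the coset $h\prod_vQ_v$ has no fixed vertex of level $n$. Jensen's inequality gives
$$p_{n-1}-p_n\ \ge\ p_{n-1}\,\mathbb E\big[(d!)^{-Y}\mid Y\ge1\big]\ \ge\ \psi(p_{n-1}),\qquad \psi(x)=x\,(d!)^{-1/x}.$$
The function $\psi$ is positive and increasing for $x>0$. Summing over $n\le k$ gives $\psi(p_k)\le1/k$. ∎

**Lemma 6.** *Let $e\ge2$ be even or not a divisor of $d$. If every $Q_v$ contains an $e$-cycle, then (D) holds.*

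*Proof.* The subgroup generated by the $e$-cycles of $Q_v$ is normalized by the stabilizer of $v$, which is transitive on the children of $v$. Hence its orbits $O$ on the children have equal size, dividing $d$. Each $e$-cycle is supported in one orbit. So this subgroup is a direct product $\prod_O R_O$, where $R_O$ is transitive on $O$ and contains an $e$-cycle.

An orbit with $hO\ne O$ contributes no fixed points. It remains to show that if $hO=O$, then some element of $hR_O$ has no fixed point in $O$.

Suppose not. The average number of fixed points in a coset of a transitive group is $1$. So every element of $hR_O$ has exactly one fixed point in $O$.

Let $\tau\in R_O$ be an $e$-cycle with support $\Sigma$. Identify $\Sigma$ with $\mathbb Z/e$ so that $\tau y=y+1$, and fix $x\in\Sigma$. Let $g$ be any element of $hR_O$ fixing $x$; one exists by transitivity. Each $g\tau^i$ agrees with $g$ outside $\Sigma$, so its unique fixed point lies in $\Sigma$. Thus for each $i\in\mathbb Z/e$ there is exactly one $y\in\Sigma$ with $g^{-1}y=y+i$. Different $i$ give different $y$. Therefore $g\Sigma=\Sigma$, and $y\mapsto g^{-1}y-y$ permutes $\mathbb Z/e$. Summing over $y$ gives $e\mid e(e-1)/2$, so $e$ is odd.

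Let $U$ be the stabilizer of $x$ in $R_O$. The preceding argument applies to every element of $gU$, so $U$ preserves $\Sigma$. Then $\Sigma$ is the orbit of $x$ under $\langle U,\tau\rangle$. Hence $e=[\langle U,\tau\rangle:U]$ divides $[R_O:U]=|O|$, which divides $d$. So $e$ is an odd divisor of $d$, a contradiction. ∎

*Proof of Theorem A.* Fix $k$. Apply Lemma 3 for $j=1,\dots,k$ to each vertex of level $n_0$, over its field of definition. By Lemma 1, if $m$ is large, then for every $\alpha\in f^{-m}(a)$ the group $H=G_k(\alpha)$ is transitive and every $Q_v$ contains an element $\sigma$ as in Lemma 3. We check (D).

In case (i), $e_q=e$. So $\sigma$ is an $e$-cycle and Lemma 6 applies.

In case (ii), $e=d$. Take $q$ as in (ii), and let $S$ contain the primes dividing $d$. The children of $v$ have the form $\zeta_d^{\,i}\theta$ with $i\in\mathbb Z/d$. An element $h$ fixing $v$ acts by $i\mapsto \lambda i+\mu$, with $\lambda\equiv1\bmod q$. The inertia element $\sigma$ fixes $\zeta_d$, so it acts by $i\mapsto i+t$. Its cycle lengths force $q\nmid t$. One of $h$ and $h\sigma$ therefore induces a nonzero translation modulo $q$, and fixes no child of $v$.

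Now let $r$ bound the number of Galois orbits on a level of $T$. An element fixing a vertex of level $m+k$ also fixes its ancestor of level $m$. Hence
$$\operatorname{FPP}(G_{m+k})\le\sum_{\alpha\in f^{-m}(a)}\frac{\operatorname{FPP}(G_k(\alpha))}{[K(\alpha):K]}\le r\,\varepsilon_k .$$
The sequence $\operatorname{FPP}(G_n)$ is nonincreasing and $k$ is arbitrary, so the sequence tends to $0$.

Finally, fix $N$. For all but finitely many $\mathfrak p\in\mathcal P(f,a,b)$ we have $f^n(b)\equiv a$ for some $n\ge N$. The reduction of $f^{-N}(a)$ then contains a point rational over the residue field, namely the reduction of $f^{n-N}(b)$. Apart from finitely many $\mathfrak p$, Frobenius therefore fixes a point of $f^{-N}(a)$. By Chebotarev's theorem, $\mathcal P(f,a,b)$ has upper density at most $\operatorname{FPP}(G_N)$. Let $N\to\infty$. ∎

## 5. A local-to-global principle

In this section $F$ is a finite disjoint union of infinite $d$-ary rooted trees. Its roots are assigned a level $m\ge0$. A group $G$ acts on $F$, and $G_N$ denotes its image on the part of level at most $N$.

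For a vertex $v$, let $|v|$ be its level and $T_v$ the subtree rooted at $v$. Let $A_N(v)\cong W_{N-|v|}$ be the group of all automorphisms of the truncated forest supported on $T_v$. For $m\le j\le N$ consider the statement
$$C(j,N):\qquad A_N(v)'\le G_N\quad\text{for every vertex $v$ of level $j$}.$$
If $j<N$, it implies $C(j+1,N)$ and $C(j,N-1)$.

We first record the double commutator trick, familiar from the theory of branch groups.

**Lemma 7.** *Suppose that $\sigma\in G_N\cap A_N(u)$ moves a vertex $w$.*

*(a) Let $B\le A_N(w)$, and suppose that each element of $B$ agrees on $T_u$ with an element of $G_N$. Then $B'\le G_N$.*

*(b) If $u$ is $(N-|u|)$-full, then $A_N(v)'\le G_N$ for every $v\in T_u$ with $|v|=|w|$.*

*Proof.* The group $R=G_N\cap A_N(u)$ is normalized by the stabilizer of $u$ in $G_N$, hence by $B$. For $x,y\in B$, the element $\sigma x^{-1}\sigma^{-1}$ is supported on $T_{\sigma w}$, so it commutes with $x$ and $y$. Thus $[x,y]=[[x,\sigma],y]\in R$. This proves (a).

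For (b), take $B=A_N(w)$. Then $A_N(w)'\le R$, and $R$ is normal in $A_N(u)$. ∎

Since $W_3''\ne1$, part (b) has the following consequence.

**(†)** If $N-|z|\ge3$, the vertex $z$ is $(N-|z|)$-full, and $A_N(z)''\le G_N$, then $A_N(v)'\le G_N$ for all $v\in T_z$ of level $|z|+3$.

**Proposition 8.** *Assume that:*

- *every vertex of $F$ is $7$-full;*
- *for each $k$, all vertices of sufficiently large level are $k$-full;*
- *$C(N_0-6,N_0)$ holds for some $N_0\ge m+6$.*

*Then for each $k$, the statement $C(N-k,N)$ holds for all large $N$. If $F$ is a single tree, the third assumption follows from the first, with $N_0=m+6$.*

*Proof.* The last sentence is clear. We establish two implications.

*(I) $C(N-5,N-1)$ implies $C(N-1,N)$.*

For $d=2$ the conclusion is trivial, since $W_1'=1$. Let $d\ge3$, let $\kappa$ be the exponent of $S_d$, and let $3^r$ be the largest power of $3$ not exceeding $d$. Then $3^{r+1}\nmid\kappa$.

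The group $W_2$ has an element of order $3^{r+1}$. Extend it to an element $x\in W_4$ of the same order. This order is odd, so $x\in W_4'$. For $z$ of level $N-5$, regard $x$ as an element of $A_{N-1}(z)'\le G_{N-1}$, and lift it to $\tilde x\in G_N$.

Outside $T_z$, the element $\tilde x$ only permutes siblings of level $N$. Hence $\tilde x^\kappa\in A_N(z)$. This element moves a vertex of level $N-3$. Lemma 7(b) gives $C(N-3,N)$, and so $C(N-1,N)$.

*(II) If $C(j-4,j)$ and $C(j,N)$ hold, and the vertices of level $j-4$ are $(N-j+4)$-full, then $C(j-1,N)$ holds.*

Let $|z|=j-4$. Since $W_3''\neq1$, there are $x,y\in A_j(z)'\le G_j$ such that $[x,y]$ moves a vertex of level $j-1$. Lift them to $\tilde x,\tilde y\in G_N$.

Both lifts fix every vertex $v$ of level $j$ outside $T_z$. So $[\tilde x,\tilde y]$ acts on each such $T_v$ by an element of $A_N(v)'$. By $C(j,N)$ we can cancel all these components within $G_N$. What remains lies in $G_N\cap A_N(z)$ and moves a vertex of level $j-1$. Lemma 7(b) proves (II).

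We now show that $C(N-4,N)$ holds for all $N\ge N_0-2$. The first three cases follow from $C(N_0-6,N_0)$. For $N>N_0$, argue by induction. Implication (I) gives $C(N-1,N)$. Then apply (II) with $j=N-1,N-2,N-3$ in turn. This needs only $7$-fullness and gives $C(N-4,N)$.

Finally, fix $k>4$. For large $N$, all vertices of level at least $N-k-3$ are $(k+3)$-full. So we may continue to apply (II), with $j=N-4,\dots,N-k+1$, and obtain $C(N-k,N)$. ∎

Suppose $F$ consists of all vertices of $T$ of level at least $m$. Then $C(N-k,N)$ gives $|G_N|\ge(2^{-k}|W_k|)^{d^{N-k}}$. We have $\log|W_n|=\frac{d^n-1}{d-1}\log d!$ and $2^{d-1}\le d!$. So the conclusion of Proposition 8 gives $\dim(f,a)\ge1-(k+1)d^{-k}$ for every $k$, that is,
$$\dim(f,a)=1.\tag{2}$$

## 6. Quadratic polynomials

*Proof of Theorem B.* Conjugating over $K$, assume $f=x^2+c$. By Lemma 1, all vertices of level at least $n_0$ are $1$-full. Apply Lemma 4 to the vertices of level $n_0$. It shows that for each $k$, all sufficiently deep vertices are $k$-full. Fix $m\ge n_0$ such that every vertex of level at least $m$ is $7$-full.

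For a nonempty Galois-stable set $\Omega\subseteq f^{-m}(a)$, let $F_\Omega=\bigcup_{u\in\Omega}T_u$. Write $G_N^\Omega$ and $C_\Omega(j,N)$ for the objects of §5 attached to the Galois action on $F_\Omega$.

We prove by induction on $|\Omega|$ that the conclusion of Proposition 8 holds for $F_\Omega$. The case $\Omega=f^{-m}(a)$ gives the theorem, by (2). It suffices to find one $N\ge m+6$ for which $C_\Omega(N-6,N)$ holds.

Fix $k\ge9$ with $2^{k-9-m}>8k$. Choose $M\ge m+k$ such that the following hold whenever $n>M$ and $N=n+k$.

(a) All vertices of level at least $n$ are $k$-full.

(b) For $u\in\Omega$ and $w\in T_u$ of level $n$, every element of $A_N(w)'$ agrees on $T_u$ with an element of $G_N^\Omega$.

(c) $C_{\Omega'}(N-9,N)$ holds for every nonempty Galois-stable $\Omega'\subsetneq\Omega$.

Here (b) comes from Proposition 8 for $\operatorname{Gal}(\bar K/K(u))$ acting on the single tree $T_u$, and (c) is the induction hypothesis.

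*Step 1: an element supported on one subtree.*

Apply Lemma 3 to a vertex of $\Omega$. It gives an inertia element $\sigma$, at a prime $\mathfrak P$ of $\bar K$, acting nontrivially on $F_\Omega$. By choosing $S$ large, we may assume that $\mathfrak P\nmid2$, that $a$ and $c$ are $\mathfrak P$-integral, and that all vertices of $T$ of level at most $M$ are pairwise incongruent modulo $\mathfrak P$. The last condition is possible because $a$ is not periodic. In particular, $\sigma$ fixes all these vertices.

Call a vertex $x$ *minimal* if $\sigma$ moves $x$ and fixes its parent. Then $-x=\sigma x\equiv x$, so $x\equiv0$.

Let $w\in F_\Omega$ be a moved vertex of least level $n$. Then $n>M$ and $w$ is minimal. Let $u\in\Omega$ be its ancestor, and put $N=n+k$. Let $x\in F_\Omega$ be any minimal vertex, so that $x\equiv w$.

- If $|x|=n$, then $f^{n-m}(x)\equiv f^{n-m}(w)=u$. Hence $x\in T_u$.
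- If $|x|>n$, then $f^n(x)\equiv f^n(w)=a$. The vertex $f^n(x)$ has level $|x|-n\ge1$, so $|x|-n>M$. Hence $|x|>N$.

Thus the image of $\sigma$ in $G_N^\Omega$ lies in $A_N(u)$.

*Step 2: the Galois orbit $O$ of $u$.*

By (b) and Lemma 7(a), $A_N(w)''\le G_N^\Omega$. The Galois group is transitive on each level of $F_O$. So (†) gives
$$A_N(v)'\le G_N^\Omega\qquad\text{for all }v\in F_O\text{ of level }n+3.\tag{3}$$
Since $n+3\le N-6$, this gives the required inclusions on $F_O$. If $\Omega=O$, we are done.

*Step 3: the other orbits.*

Let $\Omega'=\Omega\setminus O$. The group $G_N^\Omega$ is a subdirect product of $G_N^O\times G_N^{\Omega'}$. Let $Y$ and $Z$ be its intersections with the two factors. By Goursat's lemma and (3),
$$|G_N^{\Omega'}/Z|=|G_N^O/Y|\le|W_{n+3}|\cdot\big(2^{k-3}\big)^{2^{n+3}}<2^{8k\cdot2^n}.$$

Let $O'\subseteq\Omega'$ be a Galois orbit. Level $N-9$ of $F_{O'}$ has at least $2^{N-9-m}>8k\cdot2^n$ vertices $z$. The groups $A_N(z)'$ commute with each other, and by (c) they lie in $G_N^{\Omega'}$.

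A group containing $t$ mutually commuting nonabelian subgroups has order at least $2^t$, because none of them lies in the product of the others. So some $A_N(z)'$ has abelian image modulo $Z$. This means $A_N(z)''\le Z\le G_N^\Omega$. By (†) and transitivity, $A_N(v)'\le G_N^\Omega$ for all $v\in F_{O'}$ of level $N-6$. Hence $C_\Omega(N-6,N)$ holds. ∎

*Proof of the Corollary.* For these $c$ the critical orbit is infinite.

Suppose $a$ is not periodic. Then $(f,a)$ is eventually stable by [JL]; we recall the argument. Modulo $2$, the map $f^2$ is a bijection of $\mathbb P^1(\bar{\mathbb F}_2)$ fixing each point of $\mathbb P^1(\mathbb F_2)$. So all points of $f^{-2n}(a)$ are congruent to $a$. By (1), for any rational point $z\equiv a$, each Galois orbit on $f^{-2n}(a)$ contributes at least $1$ to $\iota(f^{2n}(z),a)$. It suffices to choose $z$ so that this quantity is bounded.

If $a$ is not $2$-integral, take $z=\infty$. Otherwise take $z=a$. The map $f^2$ is a strict contraction of $a+2\mathbb Z_2$, so $v_2(f^{2n}(a)-a)=v_2(f^2(a)-a)<\infty$ for all $n\ge1$. Theorems A and B now apply.

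Suppose instead that $a$ lies in a cycle $C$. If $b$ has finite orbit, then $\mathcal P(f,a,b)$ is finite. Otherwise, discard the finitely many primes modulo which $b$ lies in $C$. Modulo any other prime, the orbit of $b$ can enter $C$ only through a point $-z$ with $z\in C$ and $-z\notin C$. Such a point is not periodic, so each $\mathcal P(f,-z,b)$ has density zero. ∎

## 7. Almost all polynomials

Now $K=\mathbb Q$, $a=0$, and $f\in\mathbb Z[x]$ is monic of degree $d$. Let $\mathcal C$ be a conjugacy class of $W_7$. Call a prime $p$ a *witness for $\mathcal C$* if there is $\beta\in\mathbb F_p$ such that:

- $0$ and $\beta$ are simple roots of $\bar f=f\bmod p$;
- $\bar f^{\,7}-\beta$ is separable;
- Frobenius acts on the height $7$ preimage tree of $\beta$ by an element of $\mathcal C$.

This depends only on $\bar f$. A single witness supplies a Frobenius element at every level of $T$.

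**Lemma 9.** *If $G_7(0)=W_7$ and every class has a witness, then $f$ is stable and every vertex of $T$ is $7$-full.*

*Proof.* Let $m\ge1$ and suppose that all vertices of level less than $m$ are $7$-full. Then $f^m$ is irreducible.

Let $p$ be a witness for $\mathcal C$, with associated root $\beta$. We have $\bar f^{\,m}(\beta)=0$ and
$$(\bar f^{\,m})'(\beta)=\bar f'(\beta)\,\bar f'(0)^{m-1}\ne0.$$
So $\beta$ lifts to a root $\alpha\in\mathbb Z_p$ of $f^m$. Frobenius at $p$ fixes $\alpha$ and gives an element of $G_7(\alpha)\cap\mathcal C$.

All roots of $f^m$ are conjugate. Hence for every root $\alpha$, the group $G_7(\alpha)$ meets every conjugacy class of $W_7$. By Jordan's lemma, a proper subgroup of a finite group misses some class. So $G_7(\alpha)=W_7$, and the induction continues. ∎

To find witnesses we need a monodromy computation.

**Lemma 10.** *Let $f_t=x^{d-1}(x-t)$. For every $k$, the Galois group of $f_t^k(x)-t$ over $\mathbb C(t)$ is $W_k$.*

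*Proof.* The polynomial is Eisenstein at $t$, so the group is transitive. Put $x=ty$ and $s=t^{d-1}$. This identifies the tree with the preimage tree of $1$ under $h(y)=sy^{d-1}(y-1)$. Let $\Gamma\le W_k$ be the Galois group of the latter tree over $\mathbb C(s)$. It is also transitive. We check the hypotheses of Lemma 2 for $\Gamma$.

*Double transitivity.* Let $\alpha\in1+s^{-1}\mathbb C[[s^{-1}]]$. Then $y^{d-1}(y-1)-\alpha/s$ has a root of the same form, and its complementary factor is Eisenstein over $\mathbb C[[s^{-1}]]$. So each level has a vertex whose stabilizer contains a subgroup fixing one child and transitive on the others. Since $\Gamma$ is transitive, every vertex stabilizer is $2$-transitive on the children.

*Transpositions.* The only finite nonzero critical point of $h$ is $\gamma=(d-1)/d$, of multiplicity $2$. Put $P_n(s)=h^n(\gamma)$. Then
$$P_n=sP_{n-1}^{d-1}(P_{n-1}-1),$$
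and the degrees $D_n=\deg P_n$ satisfy $D_1=1$ and $D_n=dD_{n-1}+1$.

We claim that $P_n-1$ has a root of odd multiplicity. For $d=2$ this holds because $D_n$ is odd. For $d\ge3$, let $z_n$ be the number of distinct roots of $P_n$. Then $z_1=1$ and $z_n\le z_{n-1}+D_{n-1}$, so $z_n\le(D_n+1)/2$ by induction. Thus $dP_n/ds$ has at least $(D_n-1)/2$ zeros at roots of $P_n$, counted with multiplicity. It therefore has fewer than $D_n/2$ zeros at roots of $P_n-1$. So $P_n-1$ has a simple root, proving the claim.

Let $s_0$ be a root of $P_n-1$ of odd multiplicity. It is nonzero because $P_n(0)=0$. At $s=s_0$, every orbit of $h$ passes through $1$ at most once, since $1\mapsto0\mapsto0$. Consequently, if $h^n(y)=1$ and $h^i(y)$ is critical with $0\le i<n$, then $i=0$ and $y=\gamma$. So at $s=s_0$ the only multiple root of $h^n(y)-1$ is the double root $\gamma$.

Write
$$h^n(y)-1=(y-\gamma)^2U(s,y)+(P_n(s)-1),\qquad U(s_0,\gamma)\ne0.$$
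The two roots near $\gamma$ satisfy $2\operatorname{ord}_{s_0}(y-\gamma)=\operatorname{ord}_{s_0}(P_n-1)$, which is odd. So inertia at $s_0$ acts on level $n$ as a transposition. Lemma 2 gives $\Gamma=W_k$.

The extension $\mathbb C(t)/\mathbb C(s)$ is Galois and unramified at each $s_0$. Hence the group over $\mathbb C(t)$ is normal in $W_k$, and its image in each $W_n$ contains a transposition. That image then contains $\ker(W_n\to W_{n-1})$. So the group is $W_k$. ∎

Below, "almost all" refers to the counting in Theorem C.

**Lemma 11.** *Almost all $f$ satisfy the hypotheses of Lemma 9.*

*Proof.* Odoni [O1] proved that the $n$-th iterate of the generic monic polynomial of degree $d$ in characteristic zero has Galois group $W_n$. By Hilbert's irreducibility theorem, $G_7(0)=W_7$ for almost all $f$.

Consider the affine $(d-1)$-space of pairs $(\beta,g)$, with $g$ monic of degree $d-2$, and put $f=x(x-\beta)g(x)$. On the open set where $f^7-\beta$ is separable, the labellings of the preimage tree of $\beta$ form a finite étale $W_7$-torsor. By Lemma 10, its geometric monodromy group in characteristic zero is already $W_7$ along the curve $g=x^{d-2}$. So the torsor is geometrically irreducible. It remains so over the dense open subset where also $f'(0)f'(\beta)\ne0$.

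Chebotarev's theorem for varieties over finite fields [KS, §9.7] now shows that this subset has
$$\left(\frac{|\mathcal C|}{|W_7|}+O(p^{-1/2})\right)p^{d-1}$$
points over $\mathbb F_p$ with Frobenius class $\mathcal C$. Each $\bar f$ arises from at most $d$ points.

Let $\delta_p$ be the proportion of the $p^d$ monic polynomials $\bar f$ for which $p$ is a witness for $\mathcal C$. We have shown that $\delta_p\gg1/p$ for large $p$. By the Chinese remainder theorem, the $f$ having no witness $p\le B$ have density $\prod_{p\le B}(1-\delta_p)$. This tends to $0$ as $B\to\infty$. There are only finitely many classes $\mathcal C$, so the lemma follows. ∎

**Lemma 12.** *Almost all $f$ have a free critical point of multiplicity $2$.*

*Proof.* Fix $\delta>0$, and let $A$ be the coefficient of $x^{d-1}$ in $f$. Discarding a proportion $\delta+o(1)$ of the polynomials, assume $|A|\ge\delta X$. As $X\to\infty$, the coefficients of $A^{-d}f(Ay)$ converge uniformly to those of $y^d+y^{d-1}$.

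This limit has exactly one finite nonzero critical point. It has multiplicity $2$ and nonzero critical value. Any other finite critical value is $0$. So for large $X$, the polynomial $f$ has a critical point $\gamma$ of multiplicity $2$ such that
$$|f(\gamma)|\ge16X,\qquad |f(\gamma')|\le\tfrac14|f(\gamma)|$$
for all other finite critical points $\gamma'$.

For $|z|\ge4X$ we have $\frac12|z|^d\le|f(z)|\le\frac32|z|^d$. Suppose $|z|\ge16X$ and $|z'|\le|z|/4$. Then $|f(z)|>|z|$, and the maximum principle gives
$$|f(z')|\le\tfrac32(|z|/4)^d\le\tfrac14|f(z)|.$$
By induction, $|f^j(\gamma)|$ is strictly increasing for $j\ge1$, and $|f^j(\gamma')|\le|f^j(\gamma)|/4$ for all $j\ge1$. The remaining critical point $\infty$ is fixed. Hence $\gamma$ is free. Let $\delta\to0$. ∎

*Proof of Theorem C.* By Lemmas 9, 11 and 12, almost all $f$ are stable, have every vertex $7$-full, and have a free critical point of multiplicity $2$. This gives part 1, and Theorem A gives part 2.

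For such $f$, the iterates are separable, so $0$ is not postcritical. By Lemma 4, for each $k$ all sufficiently deep vertices are $k$-full. Proposition 8 therefore applies to the single tree $T$, and (2) gives part 3. ∎

## References

[ALOS] O. Ahmadi, F. Luca, A. Ostafe, I. Shparlinski, *On stable quadratic polynomials*, Glasgow Math. J. 54 (2012).

[Be] R. Benedetto et al., *Current trends and open problems in arithmetic dynamics*, Bull. Amer. Math. Soc. 56 (2019); arXiv:1806.04980.

[BJ] N. Boston, R. Jones, *Arboreal Galois representations*, Geom. Dedicata 124 (2007).

[Br] A. Bridy et al., *Finite ramification for preimage fields of post-critically finite morphisms*, Math. Res. Lett. 24 (2017).

[FR] J. Fariña-Asategui, S. Radi, *Fixed-point proportion of geometric iterated Galois groups*, arXiv:2601.16173.

[GNT] C. Gratton, K. Nguyen, T. Tucker, *ABC implies primitive prime divisors in arithmetic dynamics*, Bull. London Math. Soc. 45 (2013).

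[HJM] S. Hamblen, R. Jones, K. Madhu, *The density of primes in orbits of $z^d+c$*, Int. Math. Res. Not. (2015).

[J] R. Jones, *The density of prime divisors in the arithmetic dynamics of quadratic polynomials*, J. London Math. Soc. 78 (2008).

[JKMT] J. Juul, P. Kurlberg, K. Madhu, T. Tucker, *Wreath products and proportions of periodic points*, Int. Math. Res. Not. (2016).

[JL] R. Jones, A. Levy, *Eventually stable rational functions*, Int. J. Number Theory 13 (2017).

[K] J. König, *On the set of stable primes for postcritically infinite maps over number fields*, arXiv:2408.13477.

[Ka] B. Kadets, *Large arboreal Galois representations*, J. Number Theory 210 (2020).

[KS] N. Katz, P. Sarnak, *Random Matrices, Frobenius Eigenvalues, and Monodromy*, Amer. Math. Soc., 1999.

[LP] C. Leung, C. Petsche, *The Minkowski dimension of the image of an arboreal Galois representation*, arXiv:2512.18825.

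[O1] R. W. K. Odoni, *The Galois theory of iterates and composites of polynomials*, Proc. London Math. Soc. 51 (1985).

[O2] R. W. K. Odoni, *On the prime divisors of the sequence $w_{n+1}=1+w_1\cdots w_n$*, J. London Math. Soc. 32 (1985).

[R] S. Radi, *The inverse Galois problem of iterated Galois groups and their fixed-point proportion*, arXiv:2608.14524.

[S] M. Stoll, *When do all iterates of $x^2+a$ have maximal Galois group?*, arXiv:2611.14014.

[T] T. Tucker, *A counterexample to the eventual stability conjecture*, arXiv:2610.28688.
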